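\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title[Local CR invariants of all weights]
{Local CR invariants of all weights and the self-dual Einstein ACH metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\C{\mathbb{C}}
\newcommand\bM{\mathbb{M}}
\newcommand\bO{\mathbb{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\fe{\mathfrak{e}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fu{\mathfrak{u}}
\newcommand\ve{\varepsilon}
\newcommand\pa{\partial}
\newcommand\ol{\overline}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
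\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the local scalar invariants of strictly pseudoconvex CR manifolds for every dimension and every weight. Apart from the obstruction density and one series of invariants with quadratic leading terms, they are obtained from Fefferman's Weyl invariants by continuation in the dimension. Their number is given by a closed formula. In dimension three we also prove that every local CR invariant is a Weyl invariant of the ambient metric associated with the self-dual Einstein ACH metric, which answers a question of Marugame.
\end{abstract}
\maketitle

\section{Introduction}
By Weyl's invariant theory, each local scalar invariant of a Riemannian metric is a linear combination of complete contractions of covariant derivatives of the curvature. In his study of the Bergman kernel, Fefferman \cite{F2} asked for a similar description of the local invariants of a strictly pseudoconvex hypersurface $M\subset\C^{n+1}$. At each point, $M$ can be put formally in Moser's normal form \cite{CM}
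\[
N(A):\quad \operatorname{Im}z^{n+1}=|z|^2+\sum_{p,q\ge2,\ l\ge0}A^l_{p\ol q}(z,\ol z)\,u^l .
\]
Here $z\in\C^n$, $u=\operatorname{Re}z^{n+1}$, and $A^l_{p\ol q}$ is a polynomial of bidegree $(p,q)$, which we regard as a symmetric tensor. A {\it CR invariant of weight $w$} is a complex polynomial $I(A)$ such that
\[
I(\wt A)=|\det\Phi'(0)|^{-2w/(n+2)}I(A)
\]
whenever a formal biholomorphism $\Phi$ fixing $0$ maps $N(A)$ to $N(\wt A)$. It defines a density of weight $(-w,-w)$ on $M$. We write $\cI_w$ for the space of these invariants, and call the homogeneous part of lowest degree of $I$ its {\it leading term}.

The main source of CR invariants is the ambient metric, a Lorentz--K\"ahler metric built from an approximate solution to the complex Monge--Amp\`ere equation \cite{F1}. Linear combinations of complete contractions of covariant derivatives of its curvature are called {\it Weyl invariants}. The equation is obstructed at finite order by the {\it obstruction density} $\cO\in\cI_{n+2}$, and the metric is ambiguous beyond this order. The work of Fefferman, Bailey--Eastwood--Graham and Hirachi gives the following, where the approximate solution is taken from the class introduced in \cite{H1}.

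\begin{thm}[{\cite{F2, BEG}, \cite[Theorem 3]{H1}}]\label{known}
If $w\le n+3$, or if $n=1$ and $w\le5$, the Weyl invariants of weight $w$ are CR invariants, and they exhaust $\cI_w$.
\end{thm}

These bounds are sharp. For higher weights, Hirachi \cite{H1} proved that the CR invariants are those Weyl invariants which do not depend on the ambiguity, and he left open the problem of finding them; see also \cite[\S7]{H3}. For $n=1$, the spaces $\cI_w$ have been computed up to weight six \cite{Gr, HKN, H2}.

In dimension three there is another candidate for a complete construction. Marugame \cite{M1} showed that a CR three-manifold is the infinity of a self-dual Einstein ACH (asymptotically complex hyperbolic) metric, which is unique to infinite order. In \cite{M2} he lifted it to a new ambient metric $\wt g$ with a Killing field $K$. This metric is in general neither K\"ahler nor Ricci flat, but it has no ambiguity, and he asked whether its Weyl invariants give all CR invariants.

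In this paper, we determine $\cI_w$ for all $n$ and $w$, and we answer Marugame's question. To state the first result, consider a linear combination $I_N$ of complete contractions of the tensors $A^l_{p\ol q}$ whose coefficients are rational functions of $N$. Suppose that $I_N$ is a Weyl invariant of weight $w$ in $\C^{N+1}$ for all large $N$. If the coefficients have no pole at $N=n$, we call the polynomial $I_n$ a {\it continued Weyl invariant}. These form a vector space $\cW_w$. With $x_+=\max(x,0)$, we set
\[
e(n,w)=\Bigl\lfloor\frac{w-n-4}{2}\Bigr\rfloor_+-\Bigl\lfloor\frac{w-2n-3}{2}\Bigr\rfloor_+ .
\]

\begin{thm}\label{structure}
For all $n,w\ge1$, we have
\[
\cI_w=\cW_w\oplus\cX_w .
\]
Here $\cX_{n+2}=\C\cO$, and for $w\ne n+2$ the space $\cX_w$ has a basis of $e(n,w)$ invariants $P_b\cO$, where the $P_b$ are the CR invariant linear differential operators constructed in \S\ref{exceptional}. Moreover, every homogeneous polynomial in $A$ which satisfies the transformation law for the linearized action on normal forms is the leading term of a CR invariant.
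\end{thm}

The invariants $P_b\cO$ have quadratic leading terms. They are absent for $n=1$. For each $n\ge2$ they occur in infinitely many weights, beginning with $w=n+6$.

The theorem does not give a closed expression for each invariant, but we can count the invariants in closed form. Let $a(n,w,d)$ be the dimension of the space of leading terms of degree $d$, so that $\dim\cI_w=\sum_d a(n,w,d)$. Let $\gamma(d,w)$ be the number of isomorphism classes of directed multigraphs without loops which have $d$ vertices, $w+d$ edges, and all in-degrees and out-degrees at least two. For a unitary $n\times n$ matrix $U$ and a real variable $s$, put
\begin{align*}
D(s,U)&=(1-s^2)|\det(1-sU)|^2,\\
v(s,U)&=\frac1{s^2}\Bigl(\frac1{D(s,U)}-2\operatorname{Re}\frac{1+s\tr\ol U}{(1-s^2)\det(1-sU)}+|1+s\tr U+s^2|^2-s^2\Bigr).
\end{align*}

\begin{thm}\label{count}
Let $n,w\ge1$.
\begin{enumerate}[\rm(i)]
\item $a(n,w,1)$ is $1$ if $w=n+2$, and $0$ otherwise.
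\item If $n\ge2$, then $a(n,w,2)=\lfloor w/2\rfloor+e(n,w)$.
\item If $3\le d\le n$, then $a(n,w,d)=\gamma(d,w)$.
\item If $d\ge n+1$, then $a(n,w,d)$ is the coefficient of $s^{2w}t^d$ in
\[
\int_{U(n)}D(s,U)\exp\Bigl(\sum_{k\ge1}\frac{t^k}{k}\,v(s^k,U^k)\Bigr)dU,
\]
where $dU$ is the Haar probability measure.
\end{enumerate}
\end{thm}

For example, when $n=1$ we have $v=(x^3y+xy^3-x^3y^3)/D$ with $x=sU$, $y=s\ol U$, and we obtain
\[
\begin{array}{c|cccccccccc}
w&1&2&3&4&5&6&7&8&9&10\\ \hline
\dim\cI_w&0&0&1&1&2&3&6&13&30&68
\end{array}
\]
In this dimension, the self-dual Einstein metric yields an exact analogue of Weyl's theorem:

\begin{thm}\label{three}
Every local CR invariant of three dimensional strictly pseudoconvex CR manifolds is a linear combination of complete contractions of tensor products of $K$, $\nabla K$ and $\nabla^mR$ $(m\ge0)$. Here $\nabla$ and $R$ are the Levi-Civita connection and the curvature of the ambient metric $\wt g$ associated with the self-dual Einstein ACH metric.
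\end{thm}

Let us comment on the proofs. We regard $\cI_w$ as a Lie algebra cohomology group of degree zero and study the higher cohomology as well. For polynomials of degree $d>n$ it vanishes. For $d\le n$ it need not vanish; we bound it from above, and then construct enough invariants to attain the bound. Continuation in the dimension is familiar from Branson's definition of the $Q$-curvature \cite{Br}, and the use of Casimir operators to produce invariant objects follows \v Cap--Sou\v cek \cite{CS}. The last step in the proof of Theorem \ref{three} adapts the weak Weyl invariants of \cite{BEG}, using a tangential operator as in Gover's conformal invariant theory \cite{Go}.

This paper is organized as follows. In \S2, we describe the action on normal forms and its linearization. In \S3, we study the invariants of the linearized action. In \S4, we construct CR invariants and prove Theorems \ref{structure} and \ref{count}. Finally, in \S5 we prove Theorem \ref{three}.

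\section{Normal forms and CR invariants}
\subsection{The isotropy action}
The normal form is subject to the trace conditions
\begin{equation}\label{trace}
\tr A^l_{2\ol2}=0,\qquad \tr^2A^l_{2\ol3}=\tr^2A^l_{3\ol2}=0,\qquad \tr^3A^l_{3\ol3}=0 .
\end{equation}
Let $\mathcal N$ be the space of normal forms, $\cA$ the algebra of complex polynomials on $\mathcal N$, and $\fm\subset\cA$ the ideal of the hyperquadric $A=0$. By \cite{CM}, the isotropy group $H$ of the hyperquadric at $0$ acts simply transitively on the normal coordinate systems at a point of $M$. Hence it acts on $\mathcal N$ and on $\cA$, and it preserves $\fm$.

The group $H$ is connected. Its complexified Lie algebra is the subalgebra $\fp=\fg_0\oplus\fn_+$ of block upper triangular matrices, with blocks $(1,n,1)$, in
\[
\fg=\mathfrak{sl}(n+2,\C)=\fn_-\oplus\fg_0\oplus\fn_+ .
\]
We write $\fn_-=\fe\oplus\fe'\oplus\ft$, where the summands have the roots $\ve_j-\ve_0$, $\ve_{n+1}-\ve_j$ $(1\le j\le n)$ and $\ve_{n+1}-\ve_0$. They correspond to the directions of $z$, $\ol z$ and $u$, and $\fe'\cong\fe^*\otimes\ft$. A weight is written as $\lambda=(\lambda_0,\dots,\lambda_{n+1})$ with $\sum\lambda_j=0$, and we call $(x,y)=(-\lambda_0,\lambda_{n+1})$ its {\it biweight}. The coefficients of $A^l_{p\ol q}$ have the biweight $(p+l-1,\,q+l-1)$. Therefore
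\begin{equation}\label{bound}
\text{every biweight of $\fm^d$ satisfies } x\ge d,\ y\ge d .
\end{equation}

All modules below are direct sums of finite dimensional irreducible $\fg_0$-modules. Their biweights are bounded from below and have finite multiplicity. For such a module $N$, let $N_w$ be the subspace on which $\fg_0$ acts as on $\ft^w:=\ft^{\otimes w}$. The weight of $\ft^w$ is $\mu_w=(-w,0,\dots,0,w)$. If $\delta$ is half the sum of the positive roots, then
\begin{equation}\label{mu}
\mu_w+\delta=\Bigl(\frac{n+1}2-w,\ \frac{n-1}2,\ \frac{n-3}2,\dots,-\frac{n-1}2,\ w-\frac{n+1}2\Bigr).
\end{equation}
We set
\[
H^i_w(N)=H^i(\fn_+,N)_w,\qquad \chi_w(N)=\sum_i(-1)^i\dim(\wedge^i\fn_-\otimes N)_w .
\]
Then $\cI_w=H^0_w(\cA)$. Since $\fn_+^*\cong\fn_-$, the number $\chi_w(N)$ is the Euler characteristic of $H^*_w(N)$. For a $\fg$-module it is also that of $H_*(\fn_-,N)_w$. We always assume $w\ge1$.

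The map $(z,z^{n+1})\mapsto(\ol z,-\ol{z}{}^{\,n+1})$ normalizes $H$ and induces a complex linear involution of $\cA$. We call its eigenvectors {\it even} or {\it odd}.

\subsection{Linearization}
Put $V=\fm/\fm^2$, so that $\fm^d/\fm^{d+1}=S^dV$. The leading terms of degree $d$ of elements of $\cI_w$ lie in $H^0_w(S^dV)$, which is the space of invariants of the linearized action.

We recall the description of $V$; see \cite{CM} and \cite[\S6]{H3}. An infinitesimal deformation $\operatorname{Im}z^{n+1}=|z|^2+\epsilon f$ of the hyperquadric is given by a density $f$ of weight $(1,1)$. The dual of the space of complex jets of such $f$ at $0$ is the generalized Verma module $\bM:=\bM(-1)$, where
\[
\bM(w)=U(\fg)\otimes_{U(\fp)}\ft^w .
\]
The normal components of formal holomorphic vector fields form a submodule of the space of jets, isomorphic to the module of these vector fields. Their complex conjugates form a second submodule. The intersection of the two is isomorphic to $\fg$, and their sum is complementary to $\mathcal N\otimes\C$. Dually, we have an exact sequence
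\begin{equation}\label{exact}
0\longrightarrow V\longrightarrow\bM\overset{\pi}{\longrightarrow}C_1\oplus C_2\longrightarrow\fg\longrightarrow0,
\end{equation}
which makes $V$ a $\fg$-module. Here $C_1=U(\fg)\otimes_{U(\fp\oplus\fe')}\fu^*$, where $\fu=\fe\oplus\ft$ is the standard representation of the Levi factor $\mathfrak{gl}(n+1)$ of $\fp\oplus\fe'$. The module $C_2$ is obtained by exchanging $\fe$ and $\fe'$.

The algebra $\bigoplus_jU(\fn_-)_j$ is the polynomial ring $\C[\Delta,\tau]$, where $\Delta$ is the sublaplacian and $\tau$ spans $\ft$. The antipode $B\mapsto B^t$ of $U(\fn_-)$ acts on it by $(\Delta,\tau)\mapsto(\Delta,-\tau)$, and so does the parity involution. Let $v_0$ be the generator of $\bM$. The linearization of $\cO$ is a CR invariant operator whose principal part is a nonzero multiple of $\Delta^{n+3}$ \cite{Gr, HMM}. Thus, up to a constant factor, the leading term of $\cO$ is
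\[
o=\Box v_0\in H^0_{n+2}(V),\qquad \Box\in\Delta^{n+3}+\tau\,\C[\Delta,\tau].
\]
Since $U(\fn_-)$ has no zero divisors, $o$ generates a submodule $\bO\cong\bM(n+2)$ of $V$. We set $L=V/\bO$.

\subsection{Weyl invariants in large dimensions}
Let $R^{(p,q)}$ be the covariant derivative of type $(p-2,q-2)$ of the curvature of Fefferman's ambient metric. Let $\Gamma$ be one of the graphs counted by $\gamma(d,w)$. We place the symmetrization of $R^{(p,q)}$ at each vertex of out-degree $p$ and in-degree $q$, and contract along the edges. This defines a Weyl invariant $W_\Gamma\in\fm^d$ of weight $w$.

\begin{lem}\label{stable}
If $n>2w$, the $W_\Gamma$ form a basis of $\cI_w$, and $a(n,w,d)=\gamma(d,w)$. In this case every element of $\cI_w$ has no linear part and has an even quadratic part.
\end{lem}
\begin{proof}
By the Ricci and Bianchi identities, $R^{(p,q)}$ is symmetric modulo products of curvatures. The ambient Ricci tensor vanishes to order $n$, so the tensors $R^{(p,q)}$ which occur in weight $w$ are also trace-free modulo such products. By Theorem \ref{known} and descending induction on the number of factors, the $W_\Gamma$ span $\cI_w$.

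Let $f(z,\ol z)$ be a harmonic polynomial whose terms have bidegrees $p,q\ge2$. The corresponding variation of the ambient potential is a multiple of $|\zeta^0|^2f(\zeta^j/\zeta^0)$, where $\zeta^0,\dots,\zeta^{n+1}$ are the linear coordinates of the flat ambient space. It does not depend on $\zeta^{n+1}$. Hence the degree $d$ part of $W_\Gamma$, evaluated at $f$, is a nonzero multiple of the contraction along $\Gamma$ of the Taylor coefficients of $f$. Now assign a coordinate $z^\alpha$ to each of the $w+d\le2w$ edges $\alpha$ of a graph $\Gamma'$, and take
\[
f=\sum_{i}t_i\prod_{\alpha\text{ leaves }i}z^\alpha\prod_{\alpha\text{ enters }i}\ol z^\alpha,
\]
where $i$ runs over the vertices. This is harmonic since $\Gamma'$ has no loops. The coefficient of $t_1\cdots t_d$ in the contraction along $\Gamma$ is nonzero exactly when $\Gamma\cong\Gamma'$. So the degree $d$ parts of the $W_\Gamma$ are linearly independent.

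Finally, $\gamma(1,w)=0$. The parity involution reverses the edges, and a graph with two vertices is isomorphic to its reverse.
\end{proof}

\section{The linearized problem}
\subsection{Invariants of high degree}
\begin{lem}\label{vanish}
\begin{enumerate}[\rm(i)]
\item If $d\ge n+1$, then $H^i_w(S^dV)=0$ for $i\ge1$.
\item The module $\bO$ is simple. For any $\fp$-module $N$ we have $H^i_w(\bO\otimes N)=0$ for $i\ge1$, and taking the coefficient of $o$ gives an isomorphism $H^0_w(\bO\otimes N)\cong N_{w-n-2}$.
\item The only simple submodule of $\bM$ is $\bO$. The space $H^0_w(V)$ is $\C o$ for $w=n+2$ and is zero otherwise. The element $o$ is even, that is, $\Box^t=\Box$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\lambda+\delta$ is a permutation of \eqref{mu} with $w\ge n+1$, and that the biweight of $\lambda$ satisfies $x,y\ge n+1$. The first entry of $\lambda+\delta$ is at most $-(n+1)/2$, and the last one is at least $(n+1)/2$. It follows that $x=y=w$.

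(i) We may replace $S^dV$ by the submodule generated by the biweights with $x+y\le2w$. This has finite length, so it suffices to treat a simple subquotient $N$, of highest weight $\lambda$. Suppose $H^i_w(N)\ne0$. Then $w\ge n+1$ by \eqref{bound}, and the Casselman--Osborne theorem \cite{CO} shows that $\lambda+\delta$ is a permutation of $\mu_w+\delta$. Thus $\lambda$ has the biweight $(w,w)$, and $(\wedge^i\fn_-\otimes N)_w=0$ unless $i=0$.

(ii) By the first paragraph, every highest weight vector in $\bM(n+2)$ is a multiple of the generator, so $\bO$ is simple. It is then isomorphic to its contragredient, so as a $\fp$-module it is coinduced from the $\fg_0$-module $\ft^{n+2}$. Hence $\bO\otimes N$ is coinduced from $\ft^{n+2}\otimes N$, and Shapiro's lemma applies.

(iii) Any two nonzero left ideals of $U(\fn_-)$ intersect, which gives the first assertion. If $H^0_w(V)\neq0$, then $\mu_w+\delta$ is a permutation of $\mu_{-1}+\delta$, so $w=n+2$. A nonzero element of $H^0_{n+2}(V)$ generates a simple submodule, so it is a multiple of $o$. In particular $o$ is even or odd, and the term $\Delta^{n+3}$ shows that it is even.
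\end{proof}

The space $V_j$ has the basis $\tr^pA^l_{p\ol p}$ with $p\ge4$ and $p+l-1=j$, and these elements have parity $(-1)^l$. The space $\bO_j$ has the basis $\Delta^k\tau^lo$ with $k+l=j-n-2$. Counting the odd elements, we find
\begin{equation}\label{odd}
\dim L^{\rm odd}_{w-n-2}=e(n,w).
\end{equation}

The invariants of high degree are given by an explicit projection. Let $\{Y_i\}$ and $\{Z_i\}$ be bases of $\fn_-$ and $\fn_+$ which are dual for the trace form. On $(S^dV)_w$ we define
\begin{gather*}
\Omega=\sum_iY_iZ_i,\qquad \Pi=\prod_{(p,q,j)}\Bigl(1+\frac{\Omega}{\kappa_{pqj}(n)}\Bigr),\\
\kappa_{pqj}(n)=p(w-n-p)+q(w-n-q)+j(2w-n-1-p-q-j).
\end{gather*}
The product is over the nonzero triples of nonnegative integers with $p+j\le w-d$ and $q+j\le w-d$. All these $\kappa_{pqj}(n)$ are positive if $n<d$ and negative if $n>2w$.

\begin{lem}\label{projection}
If $n<d$ or $n>2w$, then $\Pi$ is a projection of $(S^dV)_w$ onto $H^0_w(S^dV)$.
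\end{lem}
\begin{proof}
Clearly $\Pi$ is the identity on $H^0_w(S^dV)$. Let $\phi\in(S^dV)_w$. The irreducible $\fg_0$-submodules of $\fn_+U(\fn_+)\phi$ have highest weights
\[
\lambda_{pqj}=\mu_w+p(\ve_0-\ve_n)+q(\ve_1-\ve_{n+1})+j(\ve_0-\ve_{n+1}),
\]
with $pq=0$ if $n=1$, and by \eqref{bound} only triples in the above range occur. Let $\mathcal C$ be the Casimir element and $c(\lambda)=|\lambda+\delta|^2-|\delta|^2$. If we filter $\fn_+U(\fn_+)\phi$ by $p+q+2j$, then $\fn_+$ acts trivially on the quotients. Hence this space is annihilated by the product of the operators $\mathcal C-c(\lambda_{pqj})$. As $\mathcal C$ is central, the product maps $\phi$ into $H^0_w(S^dV)$. On $(S^dV)_w$ we have $\mathcal C=c(\mu_w)+2\Omega$, and \eqref{mu} gives $c(\mu_w)-c(\lambda_{pqj})=2\kappa_{pqj}(n)$.
\end{proof}

\subsection{A contravariant form}
For $d\le n$ we will pass from $\fn_+$-cohomology to $\fn_-$-homology by the following lemma.

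\begin{lem}\label{dual}
The module $L$ carries a nondegenerate contravariant form.
\end{lem}
\begin{proof}
Let $\bM\supset\bM^1\supset\bM^2\supset\cdots$ be the Jantzen filtration defined by the family $\bM(-1+s)$. Each quotient $\bM^i/\bM^{i+1}$ has a nondegenerate contravariant form, so it suffices to show $\bM^2=V$ and $\bM^3=\bO$.

For a weight $\lambda$, let $\xi(\lambda)$ be the alternating sum, over the Weyl group $S_n$ of $\fg_0$, of the characters of the Verma modules with highest weights $\sigma\cdot\lambda=\sigma(\lambda+\delta)-\delta$. Since $\mu_{-1}$ is dominant integral, Jantzen's determinant formula \cite{J} gives
\[
\sum_{i\ge1}\ch\bM^i=\sum_{\beta}\xi(s_\beta\cdot\mu_{-1}),
\]
where $\beta$ runs over all roots of $\fn_+$. The root $\ve_0-\ve_{n+1}$ contributes $\ch\bO$. The reflections in the roots $\ve_j-\ve_{n+1}$ $(1\le j\le n)$ represent the nontrivial cosets of $S_n$ in $S_{n+1}$. By Weyl's character formula for $\fu^*$, they contribute $\ch\bM-\ch C_1$. Likewise, the remaining roots contribute $\ch\bM-\ch C_2$. Using $\bM/\bM^1\cong\fg$ and \eqref{exact}, we obtain
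\begin{equation}\label{sum}
\sum_{i\ge2}\ch\bM^i=\ch V+\ch\bO .
\end{equation}

Next we show $V\subset\bM^2$. Let $\omega_1,\omega_{n+1}$ be the first and the last fundamental weights. We identify the module induced from the character $a\omega_1+b\omega_{n+1}$ of $\fp$ with $U(\fn_-)$. Its contravariant form $\langle\ ,\ \rangle_{a,b}$ is polynomial in $(a,b)$, and $\bM$ corresponds to $a=b=1$. The kernel of $\bM\to C_1$ is $U(\fn_-)S^2\fe'$. This subspace is a proper submodule whenever $b=1$, so it lies in the radical of $\langle\ ,\ \rangle_{a,1}$ for all $a$. Similarly, the kernel of $\bM\to C_2$ lies in the radical of $\langle\ ,\ \rangle_{1,b}$. For $\phi\in V$, the polynomial $\langle\phi,\cdot\,\rangle_{a,b}$ is therefore divisible by $(a-1)(b-1)$. Restricting to $a=b$, we get $\phi\in\bM^2$.

Now \eqref{sum} reads $\ch(\bM^2/V)+\sum_{i\ge3}\ch\bM^i=\ch\bO$. The simple module $\bO$ is not a composition factor of $C_1\oplus C_2$, because $\mu_{n+2}$ is dominant for neither of the two Levi factors $\mathfrak{gl}(n+1)$. Hence $\bM^2=V$ and $\bM^3\cong\bO$. By Lemma \ref{vanish} (iii), $\bM^3=\bO$.
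\end{proof}

\subsection{Invariants of low degree}
In this subsection we assume $2\le d\le n$, and write
\[
h_i(N)=H_i(\fn_-,N)_w,\qquad \bM'=\bM/\bO .
\]
By \eqref{exact}, the complex $\bM'\to C_1\oplus C_2\to\fg$ is a resolution of $L$. Its $d$-th graded symmetric power is a resolution $0\to S^dL\to K^0\to\cdots\to K^{2d}\to0$. Here $K^p$ is the direct sum of the modules
\[
K_{abck}=S^a\bM'\otimes\wedge^bC_1\otimes\wedge^cC_2\otimes S^k\fg
\]
with $a+b+c+k=d$ and $b+c+2k=p$.

\begin{lem}\label{terms}
\begin{enumerate}[\rm(i)]
\item If $b,c\ge1$, then $h_i(K_{abck})=0$ for $i\ge1$.
\item If $a\ge1$, then $h_i(K_{abck})=0$ for $i\ge2$.
\item If $a=0$ and exactly one of $b,c$ is zero, then $h_i(K_{abck})=0$ for all $i$.
\item $h_i(S^d\fg)=0$ unless $i=2n+1$ and $w\ge n+1$.
\item If $d\ge3$, then $h_1(K^0)=0$.
\item If $d=2$, the kernel of $h_1(K^0)\to h_1(K^1)$ has dimension $e(n,w)$.
\end{enumerate}
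\end{lem}
\begin{proof}
We use the fact that the tensor product of a free $U(\fn_-)$-module with any module is free. Its direct summands have no higher homology.

(i) As an $\fn_-$-module, $C_1\otimes C_2$ is induced from the $\fe'$-module $\fu^*\otimes C_2$, which is free over $U(\fe')$. So $C_1\otimes C_2$ is free.

(ii) The module $\bM'$ has the free resolution $0\to\bO\to\bM\to\bM'\to0$. This proves (ii), and it also shows
\begin{equation}\label{h1}
h_1(\bM'\otimes N)=\ker\bigl(\Box\colon N_{w-n-2}\to N_{w+1}\bigr).
\end{equation}

(iii) We may assume $c=0$. Then $N=K_{0b0k}$ is a summand of a free module over $U(\fu)$, and $\fu$ is an ideal of $\fn_-$. Hence $H_i(\fn_-,N)=H_i(\fe',N/\fu N)$. Suppose that an irreducible $\mathfrak{gl}(n+1)$-submodule of $N/\fu N$, with highest weight $\nu=(\nu_1,\dots,\nu_{n+1})$, contributes to $h_i(N)$. By Kostant's theorem \cite{K}, $\nu+(n,\dots,1,0)$ is a permutation of $(n,\dots,1,w)$, so $\nu_{n+1}\ge1$. On the other hand, $\fg$ is a quotient of $C_1=S(\fu)\otimes\fu^*$, so $\nu$ occurs in $S(\fu)^{\otimes d}\otimes(\fu^*)^{\otimes d}$. Since $d\le n$, Pieri's rule gives $\nu_{n+1}\le0$. This is a contradiction.

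(iv) The weight \eqref{mu} is singular for $1\le w\le n$. For $w\ge n+1$, it is made dominant by a permutation of length $2n+1$. So the claim follows from Kostant's theorem.

(v) By \eqref{h1}, it suffices to show that $\Box$ is injective on $N=(\bM')^{\otimes(d-1)}$. We use the usual filtration of $U(\fn_-)$. Let $\xi,\eta$ denote the $n$-tuples of variables given by dual bases of $\fe$ and $\fe'$. The symbol of $\Box$ is a nonzero multiple of $(\xi\cdot\eta)^{n+3}$. Thus
\[
\gr N=\bigotimes_{j=1}^{d-1}\C[\xi_j,\eta_j,\tau_j]\big/\bigl((\xi_j\cdot\eta_j)^{n+3}\bigr),
\]
and $\Box$ acts on it by a power of $q=(\sum\xi_j)\cdot(\sum\eta_j)$. This ring is a complete intersection, so it has no embedded primes. Its variety is irreducible since $n\ge2$. Since $d-1\ge2$, the polynomial $q$ does not vanish identically on this variety. So $q$ is not a zero divisor.

(vi) We compute $h_*(S^2\bM')$ by applying $h_0$ to the resolution $\wedge^2\bO\to\bO\otimes\bM\to S^2\bM$. In the coinvariants we have $B\phi\otimes\psi=\phi\otimes B^t\psi$. A chain of degree one is uniquely written as $o\otimes Bv_0$ with $B\in\C[\Delta,\tau]$ and $Bv_0\in\bM_{w-n-2}$. Its boundary, as a symmetric tensor, is
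\[
\Box v_0\otimes Bv_0+Bv_0\otimes\Box v_0=v_0\otimes\Box(B+B^t)v_0 .
\]
So it is a cycle exactly when $B$ is odd. The boundary of $o\wedge B'o$ is $o\otimes(B'-B'^t)o$, so the boundaries correspond to the odd elements of $\bO_{w-n-2}$. By \eqref{h1}, $h_1(K^1)$ is a subspace of $(C_1\oplus C_2)_{w-n-2}$, and our cycle is mapped to $\pi(Bv_0)$. The kernel is therefore $L^{\rm odd}_{w-n-2}$, and we conclude by \eqref{odd}.
\end{proof}

\begin{lem}\label{euler}
For fixed $d$ and $w$, the number $\chi_w(S^dV)-\chi_w(S^d\fg)$ is independent of $n\ge d$.
\end{lem}
\begin{proof}
Define $\wt K_{abck}$ as above with $\bM$ in place of $\bM'$. By \eqref{exact}, $\chi_w(S^dV)$ is the sum of the numbers $(-1)^{b+c}\chi_w(\wt K_{abck})$. In view of Lemma \ref{terms} (iii), it suffices to show that $\chi_w(\wt K_{abck})$ is independent of $n$ when $a+b\ge1$ and $a+c\ge1$. As $\fg_0$-modules,
\begin{align*}
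\ft\otimes\bM&=S(\fe)\otimes S(\fe')\otimes S(\ft),\\
\ft\otimes C_1&=S(\fe)\otimes(\C\oplus\fe')\otimes S(\ft),\\
\ft\otimes C_2&=(\C\oplus\fe)\otimes S(\fe')\otimes S(\ft),\\
\ft\otimes\fg&=\bigl((\C\oplus\fe)\otimes(\C\oplus\fe')\bigr)\oplus\bigl(\ft\otimes(\C\oplus\fn_-)\bigr).
\end{align*}
So $\bM^{\otimes a}\otimes C_1^{\otimes b}\otimes C_2^{\otimes c}\otimes\fg^{\otimes k}$ has the tensor factor
\[
S(\fe\otimes\C^{a+b})\otimes S(\fe'\otimes\C^{a+c})\otimes S(\ft\otimes\C^{a+b+c}).
\]
We split off the diagonal lines in $\C^{a+b}$, $\C^{a+c}$ and $\C^{a+b+c}$, which are fixed by the permutations of the factors. This gives $\wt K_{abck}=S(\fn_-)\otimes K'$, and hence $\chi_w(\wt K_{abck})=\dim K'_w$. The module $K'$ is a sum of products $\mathbb S_\lambda\fe\otimes\mathbb S_{\lambda'}\fe'\otimes\ft^j$ of Schur functors. The multiplicities do not depend on $n$, and $\lambda,\lambda'$ have at most $d$ rows. For $n\ge d$, such a product contains $\ft^w$ once if $\lambda=\lambda'$ and $|\lambda|+j=w$, and does not contain it otherwise.
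\end{proof}

\begin{prop}\label{upper}
Let $2\le d\le n$. Put $e_d=e(n,w)$ if $d=2$, and $e_d=0$ otherwise. Then
\[
\dim H^0_w(S^dV)\le\gamma(d,w)+e_d .
\]
If $n>2w$, then $\dim H^0_w(S^dV)=\gamma(d,w)$.
\end{prop}
\begin{proof}
The kernel of $S^dV\to S^dL$ is filtered with quotients $S^a\bO\otimes S^{d-a}L$, $a\ge1$. These have no higher cohomology by Lemma \ref{vanish} (ii). Thus $H^i_w(S^dV)=H^i_w(S^dL)$ for $i\ge1$, and by Lemma \ref{dual} this space is dual to $h_i(S^dL)$.

Consider the spectral sequence $h_i(K^p)\Rightarrow h_{i-p}(S^dL)$. By Lemma \ref{terms}, the only terms with $i>p$ that can be nonzero are $h_1(K^0)$ and $h_{2n+1}(S^d\fg)$. The first has dimension $e_d$ on the second page, and the other has dimension $-\chi_w(S^d\fg)$. Therefore
\begin{equation}\label{higher}
\sum_{i\ge1}\dim H^i_w(S^dV)\le e_d-\chi_w(S^d\fg),
\end{equation}
and consequently
\[
\dim H^0_w(S^dV)\le\chi_w(S^dV)-\chi_w(S^d\fg)+e_d .
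\]

By Lemma \ref{euler}, we may compute $\chi_w(S^dV)-\chi_w(S^d\fg)$ for $n>2w$. Then both terms on the right-hand side of \eqref{higher} vanish. Together with Lemma \ref{vanish} (i), this shows that $S^{d'}V$ has no higher cohomology for any $d'\ge2$. By \eqref{bound} the $\fm$-adic filtration is finite in each biweight, so $H^1_w(\fm^{d+1})=0$. Hence every element of $H^0_w(S^dV)$ lifts to $\cI_w$. Lemma \ref{stable} now gives $\chi_w(S^dV)=\dim H^0_w(S^dV)=\gamma(d,w)$.
\end{proof}

\section{Construction of the invariants}
\subsection{The exceptional invariants}\label{exceptional}
Let $f$ be a formal density of weight $(-n-2,-n-2)$ on $N(A)$. Let $\mathcal B$ be the space of polynomials in $A$ and in the Taylor coefficients of $f$ which are linear in $f$. The group $H$ acts on $\mathcal B$, and $H^0_w(\mathcal B)$ is the space of CR invariant linear differential operators from such densities to densities of weight $(-w,-w)$. We have
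\[
\fm^d\mathcal B/\fm^{d+1}\mathcal B\cong\bO\otimes S^dV,
\]
so $H^1_w(\fm^2\mathcal B)=0$ by Lemma \ref{vanish} (ii). By the same lemma, each $b\in V_{w-n-2}$ is the coefficient of $o$ in a unique element $\beta_b\in H^0_w(\bO\otimes V)$. We lift $\beta_b$ to an operator $P_b\in H^0_w(\fm\mathcal B)$. Then $P_b\cO\in\cI_w\cap\fm^2$, and its quadratic part is the image of $\beta_b$ in $\bO\cdot V\subset S^2V$.

Choose odd elements $b\in V_{w-n-2}$ which project to a basis of $L^{\rm odd}_{w-n-2}$. There are $e(n,w)$ of them by \eqref{odd}. For $w\ne n+2$, we define $\cX_w$ to be the span of the corresponding invariants $P_b\cO$. We also set $\cX_{n+2}=\C\cO$; note that $e(n,n+2)=0$.

\begin{lem}\label{independent}
The quadratic parts of these $e(n,w)$ invariants are odd and linearly independent.
\end{lem}
\begin{proof}
Since $o$ is even, the isomorphism $b\mapsto\beta_b$ preserves parity. The quadratic part of $P_b\cO$ defines an element of $(\bO\cdot V)/S^2\bO\cong\bO\otimes L$, in which the coefficient of $o$ is the class of $b$. These classes are independent.
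\end{proof}

\subsection{Dependence on the dimension}
We fix $w$, and identify $\cA$ with $\bigoplus S^dV$ by means of the coordinates $A^l_{p\ol q}$. Let $\cS=\bigoplus_d\cS^d$ be the vector space whose basis consists of the formal complete contractions of weight $w$ of $d$ tensors $A^l_{p\ol q}$ which contain none of the traces \eqref{trace}. It is finite dimensional and independent of $n$.

By Weyl's first fundamental theorem, the evaluation map $\cS^d\to(S^dV)_w$ is surjective. It is bijective if $d\le n$. Indeed, a complete contraction of $d$ symmetric tensors corresponds to a monomial in the pairings of $d$ vectors with $d$ covectors, and these pairings are algebraically independent for $d\le n$. Imposing \eqref{trace} removes exactly the span of the contractions which contain one of those traces.

In the same way, contractions with at most one free index give a space $\cS'$, independent of $n$, with an evaluation map onto $(\fn_-\otimes\cA)_w$. This map is bijective for large $n$. We consider the following maps:
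\begin{itemize}
\item the coboundary map $\pa\colon\cA_w\to(\fn_-\otimes\cA)_w$, whose kernel is $\cI_w$;
\item its degree preserving part $\pa_0$, whose kernel is $\bigoplus_dH^0_w(S^dV)$;
\item the map $\alpha\colon(\fn_-\otimes S^dV)_w\to(S^dV)_w$ given by the action of $\fn_-$.
\end{itemize}
Note that $\Omega=\alpha\pa_0$.

\begin{lem}\label{rational}
There are linear maps $\pa(t)\colon\cS\to\cS'$ and $\alpha(t)\colon\cS'\to\cS$, rational in $t$ with poles only at $0,-1,-2$, such that $\pa(n)$ and $\alpha(n)$ induce $\pa$ and $\alpha$ for every $n\ge1$. The map $\pa(t)$ does not lower the degree, and $\alpha(t)$ preserves it.
\end{lem}
\begin{proof}
Let $r_A$ be the defining function of $N(A)$, and let $\xi$ be the holomorphic vector field given by an element of the Lie algebra of $H$. The induced variation of $A$ is, up to a constant factor, $\operatorname{Re}((\xi+\eta)r_A)|_{N(A)}$. Here $\eta$ is the unique formal holomorphic vector field, with the initial conditions of \cite[\S2]{CM}, for which this series lies in $\mathcal N$. One finds $\eta$ by induction on the weight, solving at each step the linearized equation of \cite[\S2]{CM}.

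All operations in this procedure are contraction formulas independent of $n$, except for the inversion of the following three maps, which is needed to achieve \eqref{trace}. With $\tr=\sum\pa_j\pa_{\ol j}$, they act on polynomials $\phi$ of bidegree $(1,1)$, $(1,0)$ and $(0,0)$ respectively by
\begin{gather*}
\tr(|z|^2\phi)=(n+2)\phi+|z|^2\tr\phi,\qquad \tr^2(|z|^4\phi)=2(n+1)(n+2)\phi,\\
\tr^3(|z|^6\phi)=6n(n+1)(n+2)\phi .
\end{gather*}
Their inverses have only the denominators $n$, $n+1$, $n+2$. In addition, a closed loop of indices gives a factor $n$. This proves the assertion for $\pa$. The action of $\fg$ on $V$ is dual to its action on jets followed by the projection to $\mathcal N\otimes\C$, so the same argument applies to $\alpha$.
\end{proof}

\subsection{Proof of Theorems \ref{structure} and \ref{count}}
Let $\mathcal K$ be the kernel of $\pa(t)$ over the field $\C(t)$. For large $N$, it specializes to $\ker\pa(N)$, which is the space of CR invariants of weight $w$ in $\C^{N+1}$. Fix $n\ge1$, and let $\Lambda\subset\cS$ be the space of values at $t=n$ of the elements of $\mathcal K$ which are regular there. By Theorem \ref{known}, $\cW_w$ is the image of $\Lambda$ under evaluation. Since $\pa(n)\Lambda=0$, we have $\cW_w\subset\cI_w$.

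Let $\gr^d\Lambda\subset\cS^d$ be the space of leading terms of degree $d$ of $\Lambda$. It lies in the kernel of $\pa_0(n)$, where $\pa_0(t)$ is the degree preserving part of $\pa(t)$. Passing from a subspace over $\C(t)$ to the values of its regular elements preserves the dimension. We apply this to $\mathcal K$ and to its subspace of elements without quadratic part. By Lemma \ref{stable}, the elements of $\Lambda$ have no linear part and an even quadratic part, and
\begin{equation}\label{total}
\sum_{d\ge2}\dim\gr^d\Lambda=\sum_{d\ge2}\gamma(d,w),\qquad \dim\gr^2\Lambda\le\gamma(2,w).
\end{equation}

If $3\le d\le n$, evaluation embeds $\gr^d\Lambda$ in $H^0_w(S^dV)$. So $\dim\gr^d\Lambda\le\gamma(d,w)$ by Proposition \ref{upper}.

If $d>n$, define $\Pi(t)$ on $\cS^d$ by the formula for $\Pi$, using $\alpha(t)\pa_0(t)$ and $\kappa_{pqj}(t)$. It is regular at $t=n$. By Lemma \ref{projection}, the identity $\pa_0(t)\Pi(t)=0$ holds for large integers $t$, and hence identically. Wherever $\Pi(t)$ is defined, it is the identity on $\ker\pa_0(t)$, so it is a projection onto this kernel. Its rank equals its trace and is therefore constant. By the last assertion of Proposition \ref{upper}, the rank is $\gamma(d,w)$. Thus $\gr^d\Lambda$ is contained in the space $\Pi(n)\cS^d$ of dimension $\gamma(d,w)$.

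Comparing with \eqref{total}, we conclude that $\dim\gr^d\Lambda=\gamma(d,w)$ for all $d\ge2$. We now check that, for each $d$, the leading terms of degree $d$ of $\cW_w+\cX_w$ fill up $H^0_w(S^dV)$.
\begin{itemize}
\item For $d=1$, this is Lemma \ref{vanish} (iii).
\item For $d=2\le n$, the space $\gr^2\Lambda$ gives $\gamma(2,w)=\lfloor w/2\rfloor$ independent even elements. Lemma \ref{independent} gives $e(n,w)$ independent odd ones. By Proposition \ref{upper}, they form a basis.
\item For $3\le d\le n$, the space $\gr^d\Lambda$ attains the bound in Proposition \ref{upper}.
\item For $d>n$, we have $\gr^d\Lambda=\Pi(n)\cS^d$. By Lemma \ref{projection}, evaluation maps it onto $H^0_w(S^dV)$.
\end{itemize}
Subtracting leading terms successively, we obtain $\cI_w=\cW_w+\cX_w$. The sum is direct, since a nonzero element of $\cX_w$ has a leading term which is linear, or quadratic and odd. This proves Theorem \ref{structure} and the parts (i)--(iii) of Theorem \ref{count}.

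For $d>n$, Lemma \ref{vanish} (i) gives $a(n,w,d)=\chi_w(S^dV)$. Let $(s,U)$ act on $\fe$, $\fe'$, $\ft$ by $sU$, $s\ol U$, $s^2$. Then $D(s,U)$ is the character of $\sum(-1)^i\wedge^i\fn_-$. By \eqref{exact} and the formulas in the proof of Lemma \ref{euler}, $v(s,U)$ is the character of $V$. The exponential in (iv) is the character of $\bigoplus t^dS^dV$, so (iv) follows from the orthogonality of characters. \qed

\section{The self-dual ambient metric in dimension three}
In this section $n=1$. By \eqref{trace}, a coefficient $A^l_{p\ol q}$ can be nonzero only if $\max(p,q)\ge4$. Hence
\begin{equation}\label{gap}
\text{$\fm$ has no biweight with $x\le2$ and $y\le2$.}
\end{equation}
The subspaces of $\cA$ of biweights $(3,1)$, $(1,3)$ and $(3,3)$ are one dimensional. They are spanned by the Cartan tensor $Q$, its conjugate $\ol Q$, and $\cO$. The density $\cO$ is real, and up to normalization it is given in pseudo-hermitian terms by
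\begin{equation}\label{OQ}
\cO=(\nabla^1\nabla^1-iA^{11})Q_{11},
\end{equation}
where $\nabla$ and $A^{11}$ are the Tanaka--Webster connection and torsion; see \cite[\S2.1]{M1}.

\subsection{The metric}
Let $\cG$ be the metric bundle of the Fefferman conformal structure, which we identify with the canonical bundle of $M$ without the zero section. Let $E$ be the Euler field, and let $K$ be $3/2$ times the generator of the circle action. Marugame \cite[Theorems 1.2 and 1.3]{M2} constructed a metric $\wt g$ on $\cG\times(-\epsilon,\epsilon)$ with the properties below. From now on $\nabla$ is its Levi-Civita connection, and equations hold to infinite order along $\cG$.
\begin{enumerate}[(a)]
\item The pull-back of $\wt g$ to $\cG$ is the tautological tensor, $\nabla E$ is the identity, and $\rho=|E|^2$ is a defining function of $\cG$. The field $K$ is Killing, commutes with $E$, and satisfies $|K|^2=\rho/4$.
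\item With $F_{AB}=-2\nabla_AK_B$, we have
\[
\Ric_{AB}=-\frac2\rho(F_{AC}F_B{}^C-\wt g_{AB})+\frac4{\rho^2}(|F|^2-6)K_AK_B .
\]
\item Where $\rho<0$, the orthogonal complement of $E$ and $K$ is conformally identified with the tangent space of the self-dual Einstein ACH metric, and the restriction of $F$ to it is self-dual.
\item The metric is canonically determined by $M$, up to equivariant diffeomorphisms fixing $\cG$. Its Taylor coefficients are given by universal formulas in the Tanaka--Webster curvature and torsion. For the hyperquadric it is the flat ambient metric.
\end{enumerate}

A {\it Weyl tensor} will mean a complex linear combination of partial contractions of products of $\wt g$, $K$, $\nabla K$ and $\nabla^mR$, or the restriction of such a tensor to $\cG$. Since $\nabla\nabla K$ is a contraction of $K\otimes R$, the Weyl tensors are closed under $\nabla$. From (a) we get
\begin{equation}\label{EK}
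\wt g(E,K)=0,\qquad E^AF_{AB}=-2K_B,\qquad 2K^AF_{AB}=E_B,\qquad E\lrcorner\,R=0 .
\end{equation}
In particular, $E$ and $X:=\frac12E-iK$ are Weyl tensors.

\subsection{Adapted frames}
Fefferman's Lorentz--K\"ahler metric has the same pull-back to $\cG$ as $\wt g$. An isometry between null hyperplanes extends uniquely to the surrounding spaces. So the tangent bundles of the two ambient spaces along $\cG$ are canonically identified; we call this bundle $\mathcal T$. Fefferman's metric gives $\mathcal T$ a complex structure $J$, a complex volume form, and a connection which preserves them, namely the CR tractor connection \cite{CG}. Changing the sign of $K$ if necessary, we have $JE=2K$.

An {\it adapted frame} is a frame $(X,Z,Y)$ of $\mathcal T^{1,0}$, normalized by the volume form, such that $\wt g(X,\ol Y)=\wt g(Z,\ol Z)=1$ and the other hermitian products vanish. The adapted frames form the Cartan bundle of $M$, and the tractor connection corresponds to the Cartan connection $\omega$. They also correspond $H$-equivariantly to the normal coordinate systems \cite{F2, BEG}. Thus the elements of $\cA$ are functions on the Cartan bundle. By (d), the components of a Weyl tensor in an adapted frame belong to $\cA$.

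For $\xi\in\fg$, the vector field $\omega^{-1}(\xi)$ acts on $\cA$ as a derivation. It preserves $\fm$, since the elements of $\fm$ vanish identically for the hyperquadric. For the same reason, the linearization of $\omega^{-1}(\xi)\phi$ with $\phi\in\fm$ is the derivative of the linearization of $\phi$ on the flat model. So these derivations induce the $\fg$-module structure of $S^dV$.

Let $S$ be a covariant Weyl tensor with $\mathcal L_ES=2kS$. The biweight of a component of $S$ is $(-k,-k)$ plus a contribution from each argument:
\begin{equation}\label{rule}
X,\ol X:\ (0,0),\qquad Z:\ (1,0),\qquad \ol Z:\ (0,1),\qquad Y,\ol Y:\ (1,1).
\end{equation}
The same rule applies to any other natural circle invariant tensor. We say that a tensor along $\cG$ has {\it homogeneity} $(u,v)$ if $\nabla_X$ and $\nabla_{\ol X}$ act on it by $u$ and $v$.

\begin{lem}\label{tractor}
Along $\cG$ we have $2\nabla K=J$, $K\lrcorner\,R=0$ and $\Ric=0$, and $\nabla$ induces the tractor connection on $\mathcal T$. Moreover, there is a Weyl tensor $S$ of pure type, with homogeneity $(-1,-1)$ or $(-2,0)$, which has the following properties: its components lie in $\fm$, one of them is $Q$, and it vanishes when $X$ or $\ol X$ is inserted in any argument.
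\end{lem}
\begin{proof}
The tensors $2\nabla K-J$, $K\lrcorner\,R$, $\Ric$ and the difference of the two connections vanish for the hyperquadric. By \eqref{rule}, their components have biweights with $x,y\le2$. So they are zero by \eqref{gap}.

It follows that the type components of a Weyl tensor along $\cG$ are Weyl tensors. It also follows that $\nabla_\xi X=\xi^{1,0}$. Comparing $\mathcal L_X$ with $\nabla_X$, we see that
\begin{equation}\label{homog}
\text{a Weyl tensor of type $(p,q)$ with $\mathcal L_E=2k$ has homogeneity $(k-p,\,k-q)$.}
\end{equation}

The vectors $Z$ and $Y-\ol Y$ are tangent to $\cG$. Hence $R(Z,Y-\ol Y,Z,\ol Y)$ is a component of the tractor curvature, and it is a nonzero multiple of $Q$ \cite[\S3]{GG}. Both $R(Z,\ol Y,Z,\ol Y)$ and $R(Z,Y,Z,\ol Y)$ have the biweight $(3,1)$, so one of them is a nonzero multiple of $Q$. We take for $S$ a suitable multiple of the corresponding type component of $R$. It has type $(2,2)$ or $(3,1)$, and $k=1$.
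\end{proof}

\subsection{The obstruction density}
We write $\wt\Delta=\nabla^A\nabla_A$.

\begin{prop}\label{O-Weyl}
The restriction of $\wt\Delta^3|F|^2$ to $\cG$ is a nonzero multiple of $\cO$.
\end{prop}
\begin{proof}
Put $\varphi=(|F|^2-6)/4$. The square of a self-dual two-form in dimension four is a multiple of the identity. So (c) and \eqref{EK} give
\[
F_{AC}F_B{}^C-\wt g_{AB}=\varphi\bigl(\wt g_{AB}-\rho^{-1}(E_AE_B+4K_AK_B)\bigr),
\]
and (b) becomes
\[
\Ric_{AB}=2\varphi\rho^{-2}(E_AE_B+12K_AK_B-\rho\,\wt g_{AB}).
\]
Since $\Ric$ vanishes along $\cG$, we have $\varphi=\rho^3\varphi_0$ with a smooth function $\varphi_0$. The pull-back of $\rho^{-1}\Ric$ to $\cG$ is the trace-free tensor $24\varphi_0K_AK_B$. Thus $\wt g$ is an ambient metric in the sense of \cite{FG}, and this tensor is a fixed multiple of the conformal obstruction tensor. The latter does not depend on the choice of the ambient metric \cite[Chapter 3]{FG}.

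Up to normalization, Fefferman's metric has the Ricci form $-i\pa\ol\pa\log(1+\cO\rho^3)$. For this metric the same tensor is a nonzero multiple of $\cO K_AK_B$. Hence $\varphi_0|_\cG$ is a nonzero multiple of $\cO$. Finally, $E\varphi_0=-6\varphi_0$ gives
\[
\wt\Delta(\rho^j\varphi_0)=4j(j-4)\rho^{j-1}\varphi_0+\rho^j\wt\Delta\varphi_0 ,
\]
and the constants are nonzero for $j=1,2,3$.
\end{proof}

\subsection{The nonlinear invariants}
For $\xi,\eta\in\mathcal T\otimes\C$, we set
\[
\cD(\xi,\eta)=\wt g(\xi,\ol X)\nabla_{\eta^{0,1}}-\wt g(\eta,X)\nabla_{\xi^{1,0}} .
\]
This operator annihilates $\rho$, so it acts on tensors along $\cG$. It maps Weyl tensors to Weyl tensors, and by \eqref{homog} it preserves the homogeneity. Up to sign, its nonzero components are the covariant derivatives along $X,\ol X,Z,\ol Z,Y-\ol Y$, and these vectors span $T\cG\otimes\C$. Let $\mathcal U\subset\fm$ be the span of the components of all $\cD^jS$, $j\ge0$, with $S$ as in Lemma \ref{tractor}. Then $\mathcal U$ and its conjugate $\ol{\mathcal U}$ are stable under the derivations $\omega^{-1}(\xi)$.

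\begin{lem}\label{ideal}
The algebra $\cA$ is generated by $\mathcal U+\ol{\mathcal U}$. Every element of $\cI_w\cap\fm^2$ lies in the ideal $\mathfrak b$ generated by the products $\mathcal U\cdot\ol{\mathcal U}$.
\end{lem}
\begin{proof}
Let $V_1$ and $V_2$ be the images of $\mathcal U$ and $\ol{\mathcal U}$ in $V$. They are $\fg$-submodules containing $Q$ and $\ol Q$ respectively. By \eqref{OQ}, $(\fe')^2Q=\C o$, and since $\cO$ is real, $\fe^2\,\ol Q=\C o$. So $o\in V_1\cap V_2$.

If $\lambda$ is the highest weight of a composition factor of $V$, then $\lambda+\delta$ is a permutation of $\mu_{-1}+\delta=(2,0,-2)$. By \eqref{bound} and \eqref{gap}, its biweight is $(3,1)$, $(1,3)$ or $(3,3)$. It follows that $Q$ and $\ol Q$ generate $V$. Hence $V=V_1+V_2$, which proves the first assertion.

The module $V/V_2$ is generated by $Q$, and there $(\fe')^2Q=0$. So $\fe'$ acts locally nilpotently on $V/V_2$. Similarly, $\fe$ acts locally nilpotently on $V/V_1$. The ideal $\mathfrak b$ is stable under the derivations $\omega^{-1}(\xi)$. For $d\ge2$, the $d$-th graded piece of $\fm^2/\mathfrak b$ is therefore a quotient $\fg$-module of
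\[
S^dV/(V_1\cdot V_2\cdot S^{d-2}V)\cong S^d(V/V_2)\oplus S^d(V/V_1).
\]
On each simple subquotient of this module, one of $\fe,\fe'$ acts locally nilpotently. Its highest weight is then nonnegative on one of the two simple coroots, whereas $\mu_w$ takes the value $-w$ on both. Thus $H^0_w(\fm^2/\mathfrak b)=0$.
\end{proof}

The next lemma is a version of the division argument in \cite{BEG} which does not require the K\"ahler condition.

\begin{lem}\label{divide}
Let $T$ be a tensor along $\cG$ of homogeneity $(u,v)$, where $(v+2)(u+v+3)\ne0$. If $\ol X_AT$ is a Weyl tensor, then so is $T$. The same holds for $X_AT$ with $u$ and $v$ exchanged.
\end{lem}
\begin{proof}
Let $C_A$ be an ambient Weyl tensor which restricts to $\ol X_AT$; the other indices are suppressed. We may assume $\nabla_EC=(u+v+1)C$. Extend $T$ so that $\nabla_ET=(u+v)T$, and write $C_A=\ol X_AT+\rho B_A$. By (a) and \eqref{EK}, we have
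\[
\nabla_A\rho=2E_A,\qquad \nabla^A\ol X_A=3,\qquad E^A\nabla_B\ol X_A=X_B,\qquad E^A\wt\Delta\ol X_A=0,
\]
where the last identity uses $\wt\Delta K_A=-\Ric_{AB}K^B$. Along $\cG$ we obtain
\begin{align*}
\nabla^AC_A&=(v+3)T+2E^AB_A,\\
E^A\wt\Delta C_A&=2uT+4(u+v+2)E^AB_A .
\end{align*}
Hence
\[
2(u+v+2)\nabla^AC_A-E^A\wt\Delta C_A=2(v+2)(u+v+3)T,
\]
and the left-hand side is a Weyl tensor. The second assertion follows by conjugation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
By Lemma \ref{vanish} (iii) and Proposition \ref{O-Weyl}, it suffices to treat $I\in\cI_w\cap\fm^2$. By Lemma \ref{ideal}, $I$ is a linear combination of products of components of the tensors $\cD^jS$ and $\cD^j\ol S$, and each product contains at least one factor of each kind. We may keep only the products of biweight $(w,w)$. By \eqref{rule}, these contain $Z$ and $\ol Z$ equally often. We eliminate them in pairs by the identity
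\[
Z\otimes\ol Z=h-X\otimes\ol Y-Y\otimes\ol X,
\]
where $h$ is a type component of $\wt g^{-1}$. Then $I$ is a linear combination of complete contractions of the tensors $\cD^jS$, $\cD^j\ol S$ and the vectors $X,\ol X,Y,\ol Y$.

Next we eliminate $X$ and $\ol X$. Along $\cG$ we have
\[
\cD(\xi,\eta)X=-\wt g(\eta,X)\xi^{1,0},\qquad \cD(X,\eta)=-\wt g(\eta,X)\nabla_X,\qquad \cD(\xi,X)=0 .
\]
Since $X$ annihilates $S$, induction on $j$ shows that inserting $X$ in an argument of $\cD^jS$ gives a linear combination of the tensors $X\otimes h^{\otimes i}\otimes\cD^{j-1-i}S$, with lowered and permuted indices. The same is true for $\ol X$ and for $\ol S$. Each such substitution decreases the total number of operators $\cD$ and keeps the numbers of factors $S$ and $\ol S$. After finitely many steps, $X$ and $\ol X$ are paired only with frame vectors, which gives constants. Thus $I$ is a sum of terms
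\[
C(\underbrace{Y,\dots,Y}_{p},\underbrace{\ol Y,\dots,\ol Y}_{q}),
\]
where $C$ is a partial contraction of type $(p,q)$ of tensors $\cD^jS$ and $\cD^j\ol S$, and both kinds occur.

By Lemma \ref{tractor}, $S\otimes\ol S$ has homogeneity $(-2,-2)$, and every factor has nonpositive homogeneities. So the homogeneity $(u,v)$ of $C$ satisfies $u,v\le-2$. On the other hand, \eqref{rule} and \eqref{homog} give $(u,v)=(q-w,\,p-w)$. Hence $p,q\le m:=w-2$. Multiplying by $\wt g(Y,\ol X)=\wt g(\ol Y,X)=1$, we can make $p=q=m$ in all terms. Let $C$ now denote the symmetric trace-free part of their sum. This is a Weyl tensor of type $(m,m)$, and since $Y$ is null,
\[
C(Y,\dots,Y,\ol Y,\dots,\ol Y)=I .
\]

At a fixed point of $\cG$, the value of $I$ does not depend on the adapted frame, while $Y$ runs over all null vectors of type $(1,0)$ with $\wt g(Y,\ol X)=1$. The tensor $C-\ol X^{\otimes m}\otimes X^{\otimes m}I$ therefore defines a polynomial which vanishes on the null cone. As it is also trace-free, it is zero. So $\ol X^{\otimes m}\otimes X^{\otimes m}I$ is a Weyl tensor.

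Finally, we remove the factors $\ol X$ and $X$ one at a time by Lemma \ref{divide}. The tensor $\ol X^{\otimes j}\otimes X^{\otimes i}I$ has homogeneity $(i-w,\,j-w)$. After a factor $\ol X$ is removed we have $v\le-3$ and $u\le-2$, and symmetrically for $X$. So the lemma applies at every step, and $I$ is a scalar Weyl tensor.
\end{proof}

\end{document}
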